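\documentclass[12pt,a4paper,reqno,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,enumerate,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Dcal}{\mathcal{D}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Xcal}{\mathcal{X}}
\newcommand{\afr}{\mathfrak{a}}
\newcommand{\zfr}{\mathfrak{z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Prevention of Blow-up via Fractional Noise]{Prevention of Blow-up for Mass-Supercritical Schr\"odinger Equations via Fractional Noise}
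\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract.} We prove that the Schr\"odinger equation with nonlinearity $\pm|u|^{2\sigma}u$ on $\R^d$ or on a torus, $d\le4$, is globally well-posed in $H^1$ for all $\frac2d\le\sigma<\frac4d$, once its dispersion is modulated by a sufficiently rough Gaussian noise of arbitrarily small amplitude. The result is pathwise: a single null set serves all initial data. For a fractional Brownian motion with Hurst parameter $H<\frac13$ we obtain the range $2\le d\sigma<\frac4{1+H}$, which contains the focusing cubic equation on $\R^3$ and $\T^3$. The proof carries the integration by parts against local time, used for singular differential equations by Ba\~nos, Bauer, Meyer-Brandis and Proske, over to the kinetic energy of a dispersive equation.\\[0.3cm]

\textbf{Keywords.} Regularization by noise; modulated dispersion; fractional Brownian motion; local time; blow-up

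\section{Introduction}

The purpose of this paper is to show that a rough modulation of the dispersion rules out blow-up for nonlinear Schr\"odinger equations (NLS) well beyond the mass-critical power, both on the whole space and on tori. Our main tool is a local time technique from the theory of ordinary differential equations (ODEs) with singular drift.

To describe the phenomenon, we begin with the deterministic equation
\begin{equation}\label{eq:NLS}
i\partial_tu+\Delta u+\lambda|u|^{2\sigma}u=0,\qquad u|_{t=0}=u_0\in H^1(M),
\end{equation}
where $M$ is $\R^d$ or a $d$-dimensional torus and $\lambda\in\R$. It conserves the mass $\|u\|_2^2$ and the Hamiltonian $\|\nabla u\|_2^2-\lambda P(u)$, where
\[
P(u):=\frac1{\sigma+1}\int_M|u|^{2\sigma+2}dx .
\]
At fixed mass $P(u)\lesssim1+\|\nabla u\|_2^{d\sigma}$, so the $H^1$ norm stays bounded if $d\sigma<2$. For $\lambda>0$, blow-up in finite time sets in at the mass-critical power $d\sigma=2$. See R.~T.~Glassey \cite{Gla}, and \cite{Kav,OT} for the periodic problem.

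Now let the dispersion coefficient fluctuate in time, that is, consider
\begin{equation}\label{eq:main}
i\partial_tu+\dot w_t\,\Delta u+\lambda|u|^{2\sigma}u=0,\qquad u|_{t=0}=u_0\in H^1(M),
\end{equation}
for a continuous real function $w$ with $w_0=0$. Equations of this type describe optical fibres with dispersion management. The mass is still conserved, but the Hamiltonian is not.

For a Brownian motion $w$ and $M=\R^d$, global solutions were constructed by A.~de Bouard and A.~Debussche \cite{dBD} when $d\sigma<2$. A.~Debussche and Y.~Tsutsumi \cite{DT} then discovered that the noise prevents blow-up at the critical power in dimension one. This was extended to irregular deterministic paths by K.~Chouk and M.~Gubinelli \cite{CG}, to fractional Brownian motions in any dimension by R.~Duboscq and A.~R\'eveillac \cite{DR}, and to minimal assumptions on the occupation measure by T.~Robert \cite{Rob}. On the basis of scaling and simulations, R.~Belaouar, A.~de Bouard and A.~Debussche \cite{BdBD} conjectured that Brownian modulation moves the critical power from $\frac2d$ to $\frac4d$.

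Supercritical results resting on a wider range of Strichartz exponents were announced in an early version of \cite{DR} and, for a particular self-affine path, in \cite{Dub}. However, the final version of \cite{DR} stops at the critical power, and it was shown in \cite{Rob} that a modulation does not enlarge that range. Thus it has remained open whether irregularity of $w$ gives global solutions for all large data in the supercritical regime. On tori less is known. There are global results for subcritical powers on the circle \cite{CG,Ste} and local results in higher dimensions \cite{Mes,Rob}, but we know of no global result for large data even when $d\sigma=2$. Indeed, G.~Stewart \cite{Ste} proved that the quintic equation on the circle with Brownian modulation is analytically ill-posed in $L^2$. The strong regularization established in \cite{CGLLO,GGLO,Rob2} for equations of Korteweg--de Vries type relies on a non-resonance property which \eqref{eq:main} lacks.

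In this article we answer the question affirmatively in both geometries, for $d\le4$. Let $\varphi$ be any continuous function with $\varphi_0=0$, for instance $\varphi_t=t$, and let $\varepsilon\neq0$. In each of the following cases, almost surely, equation \eqref{eq:main} is globally well-posed for \emph{all} $u_0\in H^1(M)$ and all $\lambda\in\R$.
\begin{enumerate}[(a)]
\item $2\le d\sigma<4$ and $w=\varphi+\varepsilon\sum_{k\ge1}c_kB^{H_k}$, where the $B^{H_k}$ are independent fractional Brownian motions with $H_k\searrow0$ and the $c_k>0$ decay fast enough.
\item $w=\varphi+\varepsilon B^H$ with $0<H\le\frac12$, and $2\le d\sigma<\Theta(H)$, where
\begin{equation}\label{eq:Theta}
\Theta(H):=\frac4{1+H}\quad\text{if }H\le\frac13,\qquad
\Theta(H):=\frac{2(1+H)}{H(3-H)}\quad\text{if }\frac13\le H\le\frac12 .
\end{equation}
\end{enumerate}
Both statements follow from a deterministic criterion on the local time of $w$, Theorem \ref{thm:main}. Statement (a) reaches every power below $\frac4d$, but it does so with a noise rougher than Brownian motion. We do not prove the conjecture of \cite{BdBD} in its original form, since $\Theta(\frac12)=\frac{12}5$. The Brownian case of (b) does cover the mass-critical equations on tori.

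\bigskip

Our approach comes from the work of D.~Ba\~nos, M.~Bauer, T.~Meyer-Brandis and F.~Proske \cite{BBMP} on singular ODEs in Hilbert spaces; see also \cite{BNP}. There one has to bound time integrals of derivatives of an irregular drift along the noise. These are written as integrals against a local time, and the derivatives are shifted onto the local time, which is smooth by local non-determinism when the Hurst parameters are small.

The same situation is hidden in \eqref{eq:main}. Put $S(a):=e^{ia\Delta}$, $v_t:=S(-w_t)u_t$ and $P_f(a):=P(S(a)f)$. A formal computation gives
\[
\frac d{dt}\|\nabla u_t\|_2^2=\lambda P_{v_t}'(w_t).
\]
So the kinetic energy is driven by the derivative of a function, evaluated along the noise. If $v$ were constant on $[s,t]$ and $w$ had a differentiable local time $L_{s,t}$, we would get
\begin{equation}\label{eq:idea}
\int_s^tP_{v_s}'(w_\tau)\,d\tau=\int_\R P_{v_s}'(a)L_{s,t}(a)\,da=-\int_\R P_{v_s}(a)\,\partial_aL_{s,t}(a)\,da .
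\end{equation}
The integral of $P_{v_s}$ is a power of a Strichartz norm. For $\|\nabla v_s\|_2\le N$ it is at most of order $N^{d\sigma-2}$, up to an arbitrarily small loss, and this is negligible against $N^2$ when $d\sigma<4$. Note that the exponent $\frac4d$ arises here for a different reason than in \cite{BdBD}.

In reality $v$ is far from constant, since the local existence time is a negative power of $N$. We therefore apply \eqref{eq:idea} on each local existence interval and add up the results. The summation costs a power of $N$ which tends to zero with the Hurst parameter. In short,
\[
\fbox{Local theory}+\fbox{Regularity of local time}\Rightarrow\fbox{Almost conservation of $\|\nabla u\|_2^2$}.
\]
We use neither It\^o calculus nor dispersive decay, which is why the argument is pathwise and works on tori.

\bigskip

Several further ingredients are borrowed. Superpositions of fractional Brownian motions with $H_k\searrow0$ are due to O.~Amine, D.~Ba\~nos and F.~Proske \cite{ABP} and form the noise in \cite{BBMP}. Pathwise regularization through the occupation measure goes back to \cite{CaG,CG}, and our dyadic summation is the sewing argument of \cite{Gub}. The decomposition into frequency cubes is J.~Bourgain's \cite{Bou}, and it was used for non-algebraic powers in \cite{Lee,KK}. Spaces of finite $2$-variation are taken from \cite{KT,HHK}, and modulated versions appear in \cite{Rob}. The iteration of an almost conserved quantity follows the pattern of \cite{CKSTT}. Finally, the vanishing of \eqref{eq:idea} for constant $L_{s,t}$ corresponds to the conservation of kinetic energy in the continuous resonant equation of \cite{FGH}.

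\bigskip

Section 2 collects the estimates for the free Schr\"odinger group. In Section 3 we introduce the class of modulations and construct local solutions. Section 4 contains the energy estimate and the main theorem, and Section 5 applies it to Gaussian noises. The appendices contain the regularity of the local time, the integration by parts formula and two technical lemmas.

\subsection*{Notation}
Throughout, $1\le d\le4$, $2\le d\sigma<4$, $\lambda\in\R$ and $0<T<\infty$. The space $M$ is $\R^d$ or a torus $\R^d/(l_1\mathbb Z\times\dots\times l_d\mathbb Z)$ with arbitrary $l_j>0$. We write $g(z):=|z|^{2\sigma}z$. The restrictions on $d$ and $\sigma$ give $2\sigma\ge1$, $(d-2)\sigma<2$ and $H^1\subset L^{2\sigma+2}\cap L^{4\sigma}$. Hence $g:H^1\to H^{-1}$ is continuous, and $\nabla g(f)\in L^1$ obeys the chain rule for $f\in H^1$. We put
\[
r:=\frac{2(d+2)}d,\qquad m:=\frac{d+2}2,\qquad \ell:=2\sigma m,\qquad s_c:=\frac d2-\frac1\sigma .
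\]
Then $2<r\le\ell$, $\frac1m+\frac2r=1$ and $s_c=\frac d2-\frac{d+2}\ell\in[0,1)$. We fix $\delta>0$ with $s_c+3\delta\le1$, to be chosen small in Theorem \ref{thm:main}, and set
\[
\nu:=2\sigma(s_c+3\delta)=d\sigma-2+6\sigma\delta .
\]

\underline{Other conventions:}
\begin{itemize}
\item $\|\cdot\|_q$ is the norm of $L^q(M)$, $q'$ is the conjugate exponent, and $(f_1,f_2):=\operatorname{Re}\int_Mf_1\cdot\overline{f_2}\,dx$.
\item For $N\ge1$ we put $D_Nf:=(f,N^{-1}\nabla f)$ and $|f|_N:=\|D_Nf\|_2$. Note that $\|f\|_{H^s}\le N^s|f|_N$ for $0\le s\le1$.
\item $[\phi]_\alpha:=\sup_{a\ne a'}|\phi(a)-\phi(a')|/|a-a'|^\alpha$ for $0<\alpha\le1$.
\item Constants implicit in $\lesssim$ may depend on the fixed parameters, on $T$ and $w$, and on the bounds $B$ and $\mu$ below. They never depend on $N$ or on a subinterval of $[0,T]$.
\end{itemize}

\section{Preliminaries}

\subsection{Strichartz estimates}
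Let $J\subset\R$ be a compact interval.

\begin{theorem}\label{thm:Str}
Let $q\ge r$ and $\epsilon>0$. If the Fourier transform of $f\in L^2(M)$ is supported in a cube of side length $K\ge1$, then
\[
\|S(a)f\|_{L^q(J\times M)}\lesssim K^{\frac d2-\frac{d+2}q+\epsilon}\|f\|_2 .
\]
\end{theorem}

For cubes centred at the origin this is the estimate of \cite{Str} combined with Bernstein's inequality when $M=\R^d$, and it is \cite[Theorem 2.4]{BD} when $M$ is a torus. Other cubes are reduced to this case by the Galilean identity $|S(a)(e^{i\xi\cdot x}f)|(x)=|S(a)f|(x-2a\xi)$.

\subsection{A weighted norm}
On a torus Theorem \ref{thm:Str} loses derivatives even for $q=r$. The next construction places the whole loss on a weight.

Let $\Pi_j$, $j\ge0$, be smooth inhomogeneous Littlewood--Paley projections, with $\Pi_j$ localizing to $|\xi|\le2^{j+1}$. We use the Besov norms
\[
\|A\|_\Bcal:=\sum_{j\ge0}2^{j\delta}\|\Pi_jA\|_m,\qquad \|f\|_W:=\sum_{j\ge0}2^{j\delta}\|\Pi_jf\|_\ell .
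\]
For a scalar or vector valued $f\in L^2(M)$ we define
\[
\|f\|_Z^2:=\sup\Big\{\int_MA|f|^2dx:\ A\ge0,\ \|A\|_\Bcal\le1\Big\}.
\]
Both $\|\cdot\|_W$ and $\|\cdot\|_Z$ are lower semicontinuous seminorms on $L^2(M)$ with values in $[0,\infty]$.

\begin{lemma}\label{lem:Z}
The following estimates hold:
\begin{align}
\|S(a)f\|_{L^r(J;Z)}&\lesssim\|f\|_2,\label{eq:Z}\\
\|S(a)f\|_{L^\ell(J;W)}&\lesssim N^{\frac\nu{2\sigma}}|f|_N,\label{eq:W}\\
\int_M|f|^{2\sigma}|f_1||f_2|\,dx&\lesssim\|f\|_W^{2\sigma}\|f_1\|_Z\|f_2\|_Z .\label{eq:tri}
\end{align}
\end{lemma}

\begin{proof}
Let $\Qcal_j$ be a partition of frequency space into congruent cubes of side length $2^j$, and let $\Pi_Q$ be the sharp Fourier projection onto $Q$. We claim that
\begin{equation}\label{eq:cubes}
\|f\|_Z^2\lesssim\sum_{j\ge0}2^{-j\delta}\sum_{Q\in\Qcal_j}\|\Pi_Qf\|_r^2 .
\end{equation}
Let $A\ge0$ and $\|A\|_\Bcal\le1$. By Fatou's lemma we may replace $A$ by its convolution with a non-negative mollifier, so that $A=\sum_j\Pi_jA$ converges uniformly. For $Q,Q'\in\Qcal_j$ the integral $\int\Pi_jA\;\Pi_Qf\,\overline{\Pi_{Q'}f}\,dx$ vanishes unless $\operatorname{dist}(Q,Q')\le2^{j+1}$, and each $Q$ has a bounded number of such neighbours. Since $\|\Pi_jA\|_m\le2^{-j\delta}$ and $\frac1m+\frac2r=1$, H\"older's inequality gives \eqref{eq:cubes}.

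Apply \eqref{eq:cubes} to $S(a)f$ and take the norm of $L^{r/2}(J)$. Theorem \ref{thm:Str} with $q=r$ and $\epsilon=\frac\delta4$ yields
\[
\|S(a)f\|_{L^r(J;Z)}^2\lesssim\sum_{j\ge0}2^{-j\delta/2}\sum_{Q\in\Qcal_j}\|\Pi_Qf\|_2^2\lesssim\|f\|_2^2 .
\]
Next, Theorem \ref{thm:Str} with $q=\ell$ and $\epsilon=\delta$ gives
\[
\|S(a)f\|_{L^\ell(J;W)}\lesssim\sum_{j\ge0}2^{j(s_c+2\delta)}\|\Pi_jf\|_2\lesssim\|f\|_{H^{s_c+3\delta}}\le N^{\frac\nu{2\sigma}}|f|_N .
\]
Finally, as $0<\delta<1$, the norm $\|A\|_\Bcal$ is equivalent to
\[
\|A\|_m+\int_{|y|\le1}\|A(\cdot+y)-A\|_m\,\frac{dy}{|y|^{d+\delta}},
\]
and likewise for $W$ with $\ell$ in place of $m$; see \cite{Tri,ST}. Since $2\sigma\ge1$ and $\ell=2\sigma m$,
\[
\big\||f(\cdot+y)|^{2\sigma}-|f|^{2\sigma}\big\|_m\lesssim\|f\|_\ell^{2\sigma-1}\|f(\cdot+y)-f\|_\ell .
\]
Hence $\||f|^{2\sigma}\|_\Bcal\lesssim\|f\|_W^{2\sigma}$, and \eqref{eq:tri} follows from the Cauchy--Schwarz inequality.
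\end{proof}

\subsection{Fractional Brownian motion}
We denote by $B^H$, $0<H\le\frac12$, the real centred Gaussian process with continuous paths, $B_0^H=0$ and $\E|B_t^H-B_s^H|^2=|t-s|^{2H}$. We need its local non-determinism in the following form, which is contained in \cite[Lemma 7.1]{Pitt}.

\begin{lemma}\label{lem:LND}
There is a constant $\mathfrak K_H>0$ such that for all $0\le s<t$
\[
\Var\big(B_t^H\,\big|\,B_\tau^H,\ \tau\le s\big)\ge\mathfrak K_H(t-s)^{2H}.
\]
\end{lemma}

\section{Regular modulations and local solutions}

\begin{definition}\label{def:regular}
Let $0<\alpha\le1$ and $h>0$ satisfy $h(\alpha+\frac32)\le1$, and put $\gamma:=1-h(1+\alpha)$. A continuous function $w:[0,T]\to\R$ with $w_0=0$ is called \emph{$(h,\alpha)$-regular} if there is a constant $K_w$ with the following property. For all $0\le s<t\le T$ there is a function $L_{s,t}$ such that
\begin{equation}\label{eq:occ}
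\int_s^tF(w_\tau)\,d\tau=\int_\R F(a)L_{s,t}(a)\,da
\end{equation}
for every Borel function $F\ge0$, and
\begin{equation}\label{eq:L}
\|L_{s,t}\|_\infty\le K_w(t-s)^{1-h},\qquad [L_{s,t}]_\alpha\le K_w(t-s)^\gamma .
\end{equation}
\end{definition}

In this section and the next we fix such a path $w$. We put $J:=[-\|w\|_\infty-1,\|w\|_\infty+1]$ and $\Lambda_I:=K_w|I|^{1-h}$ for intervals $I\subset[0,T]$. Since $r>2$,
\begin{equation}\label{eq:gamma}
1-h>\gamma\ge\frac h2>\frac hr .
\end{equation}

For a compact interval $I$ let $V_N(I)$ be the Banach space of continuous paths $v:I\to H^1$ with finite norm
\[
\|v\|_{V_N(I)}:=\sup_{t\in I}|v_t|_N+\sup\Big(\sum_k|v_{t_{k+1}}-v_{t_k}|_N^2\Big)^{\frac12},
\]
where the second supremum runs over all partitions of $I$. As a set, $V_N(I)$ does not depend on $N$. We identify $f\in H^1$ with a constant path. For $v\in V_N(I)$ and $[s,t]\subset I$ we define, as a Bochner integral in $H^{-1}$,
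\[
X_{s,t}(v):=i\lambda\int_s^tS(-w_\tau)\,g\big(S(w_\tau)v_\tau\big)\,d\tau .
\]

\begin{definition}\label{def:solution}
A \emph{solution} of \eqref{eq:main} on $[0,T]$ is a function $u_t=S(w_t)v_t$ such that $v\in V_1([0,T])$ and $v_t=u_0+X_{0,t}(v)$ for all $t\in[0,T]$.
\end{definition}

This is the usual mild formulation, and for Brownian $w$ it corresponds to the Stratonovich equation of \cite{dBD,DT}. Every solution belongs to $C([0,T];H^1)$. Moreover $v\in C^1([0,T];H^{-1})$, so that
\[
\frac d{dt}\|v_t\|_2^2=2\lambda\big(ig(u_t),u_t\big)=0,
\]
and the mass is conserved.

\begin{proposition}\label{prop:Duhamel}
Let $I=[t_0,t_1]\subset[0,T]$ and $N\ge1$, and let $v,\wt v\in V_N(I)$ have norms at most $B$. Then there is a function $b\ge0$ with
\[
\|b\|_{L^{r'}(I)}\lesssim\Lambda_I^{1/r'}N^\nu\|v-\wt v\|_{V_N(I)}
\]
such that for all $[s,t]\subset I$
\begin{equation}\label{eq:fine}
\|X_{s,\cdot}(v)-X_{s,\cdot}(\wt v)\|_{V_N([s,t])}\le\Lambda_{[s,t]}^{1/r}\|b\|_{L^{r'}(s,t)} .
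\end{equation}
In particular, there is a constant $C_B$, independent of $N$ and $I$, such that
\begin{equation}\label{eq:contraction}
\|X_{t_0,\cdot}(v)-X_{t_0,\cdot}(\wt v)\|_{V_N(I)}\le C_B\Lambda_IN^\nu\|v-\wt v\|_{V_N(I)} .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{eq:occ}, \eqref{eq:L} and Lemma \ref{lem:Z}, for every interval $I'\subset[0,T]$
\begin{equation}\label{eq:modStr}
\|S(w_\tau)f\|_{L^r(I';Z)}\lesssim\Lambda_{I'}^{1/r}\|f\|_2,\qquad
\|S(w_\tau)f\|_{L^\ell(I';W)}\lesssim\Lambda_{I'}^{1/\ell}N^{\frac\nu{2\sigma}}|f|_N .
\end{equation}
We may assume that $\eta:=\|v-\wt v\|_{V_N(I)}>0$. Put $u_\tau:=S(w_\tau)v_\tau$ and $\wt u_\tau:=S(w_\tau)\wt v_\tau$. Let $\afr(\tau)$ and $\zfr(\tau)$ be the quantities of Lemma \ref{lem:nonlinear} for the triple $(u_\tau,\wt u_\tau,\eta)$. We apply Lemma \ref{lem:transfer} to the paths $v$, $\wt v$ and $(v-\wt v)/\eta$, with the seminorms $\|\cdot\|_W$ and $\|D_N\cdot\|_Z$. Together with \eqref{eq:modStr} this gives
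\[
\|\afr\|_{L^m(I)}\lesssim\Lambda_I^{1/m}N^\nu,\qquad\|\zfr\|_{L^r(I)}\lesssim\Lambda_I^{1/r}.
\]
Since $\frac1{r'}=\frac1m+\frac1r$, the function $b_0:=\eta\,\afr\,\zfr$ satisfies $\|b_0\|_{L^{r'}(I)}\lesssim\Lambda_I^{1/r'}N^\nu\eta$.

Let $\psi$ be a smooth, rapidly decaying test function with values in $\mathbb C^{d+1}$. By \eqref{eq:non1}, H\"older's inequality and \eqref{eq:modStr},
\begin{align}
\big|\big(D_N(X_{s,t}(v)-X_{s,t}(\wt v)),\psi\big)\big|
&\le|\lambda|\int_s^t\int_M\big|D_N(g(u_\tau)-g(\wt u_\tau))\big|\,|S(w_\tau)\psi|\,dx\,d\tau\notag\\
&\lesssim\int_s^tb_0(\tau)\|S(w_\tau)\psi\|_Z\,d\tau\notag\\
&\lesssim\Lambda_{[s,t]}^{1/r}\|b_0\|_{L^{r'}(s,t)}\|\psi\|_2 .\label{eq:dual}
\end{align}
Hence $|X_{s,t}(v)-X_{s,t}(\wt v)|_N\lesssim\Lambda_{[s,t]}^{1/r}\|b_0\|_{L^{r'}(s,t)}$. This gives continuity in $H^1$. Summing over a partition of $[s,t]$ and using $r'<2$, we obtain \eqref{eq:fine} with $b$ a constant multiple of $b_0$. Estimate \eqref{eq:contraction} is the case $[s,t]=I$.
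\end{proof}

Given a bound $\mu$ for the $L^2$ norm, we put $B:=2(\mu+1)$ and define the step length $\rho=\rho(N)$ by
\begin{equation}\label{eq:rho}
C_BK_w\,\rho^{1-h}N^\nu=\tfrac12 .
\end{equation}

\begin{proposition}\label{prop:local}
Let $N\ge1$, $\|f\|_2\le\mu$ and $\|\nabla f\|_2\le N$. Let $I=[t_0,t_1]\subset[0,T]$ have length at most $\rho$. Then the equation $v=f+X_{t_0,\cdot}(v)$ has a solution with $\|v\|_{V_N(I)}\le B$, and it is unique in $V_N(I)$. The solutions for two such data satisfy $\|v-\wt v\|_{V_N(I)}\le2|f-\wt f|_N$.
\end{proposition}

\begin{proof}
We have $|f|_N\le\frac B2$ and $X_{t_0,\cdot}(0)=0$. By \eqref{eq:contraction} and \eqref{eq:rho}, the map $v\mapsto f+X_{t_0,\cdot}(v)$ preserves the closed ball of radius $B$ in $V_N(I)$ and has Lipschitz constant $\frac12$ there. This proves existence and the last assertion. Any two solutions in $V_N(I)$ have norms at most some $B'$. Applying \eqref{eq:contraction} with $B'$ on consecutive short intervals shows that they coincide.
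\end{proof}

\section{Almost conservation and global solutions}

Proposition \ref{prop:local} only tells us that the kinetic energy changes by at most a multiple of $N^2$ in one step, which is compatible with blow-up. We improve this bound and conclude as follows:
\begin{enumerate}[\quad1)]
\item We write the change of the kinetic energy in one step as a limit of sums in which $v$ is frozen.
\item We estimate these sums by the integration by parts formula.
\item We add up the steps needed to cover $[0,T]$.
\end{enumerate}

In the first two subsections $v$ is the solution from Proposition \ref{prop:local} on $I=[t_0,t_1]$, and $E_t:=\|\nabla v_t\|_2^2$. Let $\Dcal_n$ be the partition of $I$ into $2^n$ intervals of equal length. We define
\[
\Xi_{s,t}:=2\big(\nabla v_s,\nabla X_{s,t}(v_s)\big),\qquad\Sigma_n:=\sum_{[s,t]\in\Dcal_n}\Xi_{s,t},
\]
where $X_{s,t}(v_s)$ is computed along the constant path $v_s$.

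\subsection{Freezing the solution}

\begin{lemma}\label{lem:increments}
For all $n\ge0$,
\[
\sum_{[s,t]\in\Dcal_n}\|v-v_s\|_{V_N([s,t])}\lesssim2^{nh/r}.
\]
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:Duhamel} on $I$ with $\wt v=0$. For $[s,t]\in\Dcal_n$ we have $v-v_s=X_{s,\cdot}(v)$ on $[s,t]$ and $\Lambda_{[s,t]}=2^{-n(1-h)}\Lambda_I$. By \eqref{eq:fine} and H\"older's inequality for sums, the left-hand side is at most
\[
\big(2^{-n(1-h)}\Lambda_I\big)^{1/r}\,2^{n/r}\,\|b\|_{L^{r'}(I)}\lesssim2^{nh/r}\Lambda_IN^\nu .
\]
Finally, $\Lambda_IN^\nu\lesssim1$ by \eqref{eq:rho}.
\end{proof}

\begin{lemma}\label{lem:limit}
We have $E_{t_1}-E_{t_0}=\lim_{n\to\infty}\Sigma_n$.
\end{lemma}

\begin{proof}
Let $[s,t]\in\Dcal_n$. Expanding the square gives
\[
E_t-E_s-\Xi_{s,t}=\|\nabla(v_t-v_s)\|_2^2+2\big(\nabla v_s,\nabla(X_{s,t}(v)-X_{s,t}(v_s))\big).
\]
We use \eqref{eq:contraction} on $[s,t]$, first for the pair $(v,0)$ and then for the pair $(v,v_s)$. As $\Lambda_{[s,t]}N^\nu\lesssim2^{-n(1-h)}$, we find
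\[
|v_t-v_s|_N\lesssim2^{-n(1-h)},\qquad|X_{s,t}(v)-X_{s,t}(v_s)|_N\lesssim2^{-n(1-h)}\|v-v_s\|_{V_N([s,t])}.
\]
Therefore $|E_t-E_s-\Xi_{s,t}|\lesssim N^22^{-n(1-h)}\|v-v_s\|_{V_N([s,t])}$. By Lemma \ref{lem:increments},
\[
|E_{t_1}-E_{t_0}-\Sigma_n|\lesssim N^2\,2^{-n(1-h-h/r)},
\]
and this tends to zero by \eqref{eq:gamma}.
\end{proof}

\subsection{Application of the integration by parts formula}

\begin{proposition}\label{prop:energy}
We have
\[
|E_{t_1}-E_{t_0}|\lesssim\rho^{\gamma}N^{\nu+2-2\alpha}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:identity} in Theorem \ref{thm:ibp}, $\Xi_{s,t}=\lambda\int_\R L_{s,t}P_{v_s}'\,da$. Estimate \eqref{eq:ibp} with $\wt f=0$ gives
\[
|\Sigma_0|\lesssim\rho^\gamma N^{\nu+2-2\alpha}.
\]
Let $s'$ be the midpoint of $[s,t]\in\Dcal_n$. Since $L_{s,t}=L_{s,s'}+L_{s',t}$,
\[
\Xi_{s,s'}+\Xi_{s',t}-\Xi_{s,t}=\lambda\int_\R L_{s',t}\,\big(P_{v_{s'}}-P_{v_s}\big)'\,da .
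\]
By \eqref{eq:ibp}, the modulus of this expression is at most a constant times
\[
(2^{-n}\rho)^\gamma N^{\nu+2-2\alpha}|v_{s'}-v_s|_N .
\]
Summing over $\Dcal_n$ with Lemma \ref{lem:increments} yields
\[
|\Sigma_{n+1}-\Sigma_n|\lesssim2^{-n(\gamma-h/r)}\rho^\gamma N^{\nu+2-2\alpha}.
\]
This is summable in $n$ by \eqref{eq:gamma}, and Lemma \ref{lem:limit} completes the proof.
\end{proof}

\subsection{Iteration and global well-posedness}
We have now assembled everything needed for our main result.

\begin{theorem}\label{thm:main}
Let $d\le4$, let $M$ be $\R^d$ or a rectangular torus, and let $\lambda\in\R$. Suppose that $w$ is $(h,\alpha)$-regular on $[0,T]$ and that
\begin{equation}\label{eq:condition}
2\le d\sigma<2+\frac{2\alpha(1-h)}{1+\alpha h}.
\end{equation}
Then for every $u_0\in H^1(M)$ equation \eqref{eq:main} has a unique solution $u$ on $[0,T]$. The map $u_0\mapsto u\in C([0,T];H^1)$ is Lipschitz continuous on bounded subsets of $H^1$. Moreover, there is $\kappa\in(0,2)$ such that for every $\mu$ and all $u_0$ with $\|u_0\|_2\le\mu$
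\begin{equation}\label{eq:almost}
\sup_{0\le t\le T}\Big|\|\nabla u_t\|_2^2-\|\nabla u_0\|_2^2\Big|\lesssim\big(1+\|\nabla u_0\|_2\big)^{2-\kappa}.
\end{equation}
\end{theorem}

\begin{proof}
By \eqref{eq:condition} we can choose $\delta$ so small that
\[
\kappa:=2\alpha-\nu\,\frac{1+\alpha h}{1-h}>0 .
\]
Let $N$ be so large that $\rho(N)\le T$, and divide $[0,T]$ into at most $2T/\rho$ intervals of length at most $\rho$. By \eqref{eq:rho}, $\rho^{\gamma-1}=\rho^{-h(1+\alpha)}$ is a constant multiple of $N^{\nu h(1+\alpha)/(1-h)}$. Furthermore,
\[
\frac{\nu h(1+\alpha)}{1-h}+\nu+2-2\alpha=2-\kappa .
\]
Hence the bounds of Proposition \ref{prop:energy}, summed over all the intervals, amount to at most $C_1N^{2-\kappa}$, where $C_1$ does not depend on $N$.

Fix $N_0\ge1$ with $\rho(N_0)\le T$ and $C_1N_0^{-\kappa}\le\frac12$, and take any $N\ge\max\{N_0,2\|\nabla u_0\|_2\}$. Suppose that the solution has been constructed up to a partition point $t_k<T$, and that its gradient has $L^2$ norm at most $N$ at all earlier partition points. Then $\|u_{t_k}\|_2\le\mu$ by conservation of mass, and Proposition \ref{prop:energy} gives
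\[
\|\nabla u_{t_k}\|_2^2\le\|\nabla u_0\|_2^2+C_1N^{2-\kappa}\le\tfrac14N^2+\tfrac12N^2\le N^2 .
\]
So Proposition \ref{prop:local} extends the solution to the next partition point. By induction we reach $T$, and a finite concatenation of paths of finite $2$-variation lies in $V_1([0,T])$.

Proposition \ref{prop:energy} also applies to the intervals $[t_k,t]$ with $t\le t_{k+1}$. Thus the choice $N=\max\{N_0,2\|\nabla u_0\|_2\}$ gives \eqref{eq:almost}. Uniqueness follows as in Proposition \ref{prop:local}. Finally, for data in a bounded subset of $H^1$ we can use the same $\mu$, $N$ and partition, and the Lipschitz bound follows by iterating the last assertion of Proposition \ref{prop:local}.
\end{proof}

\section{Examples}

We now check the hypothesis of Theorem \ref{thm:main} for the two noises of the introduction. Let $\varphi:[0,\infty)\to\R$ be continuous with $\varphi_0=0$, and let $\varepsilon\ne0$. We call \eqref{eq:main} \emph{globally well-posed} if the conclusions of Theorem \ref{thm:main} hold for every $T$.

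\begin{corollary}\label{cor:fbm}
Let $0<H\le\frac12$ and $w=\varphi+\varepsilon B^H$. There is an event of probability one on which \eqref{eq:main} is globally well-posed for all $d\le4$, all $M$, all $\lambda\in\R$ and all $\sigma$ with $2\le d\sigma<\Theta(H)$.
\end{corollary}

\begin{proof}
Let $0<\alpha\le1$ and $H(1+2\alpha)<1$. Then $H(\alpha+\frac32)<\frac12+H\le1$. So by Theorem \ref{thm:localtime}, $w$ is almost surely $(h,\alpha)$-regular on $[0,T]$ for $h>H$ sufficiently close to $H$. We use countably many triples $(h,\alpha,T)$, with $T\to\infty$, $h\to H$ and $\alpha\to\min\{1,\frac{1-H}{2H}\}$. Along them the right-hand side of \eqref{eq:condition} tends to $\Theta(H)$.
\end{proof}

For instance, for every $H<\frac13$ and every $\varepsilon\neq0$, almost surely no $H^1$ solution of
\[
i\partial_tu+(1+\varepsilon\dot B_t^H)\Delta u+|u|^2u=0
\]
on $\R^3$ or $\T^3$ blows up. The same holds for the septic equation in dimension one. For $H=\frac12$ the corollary covers the focusing quintic equation on $\T$ and the focusing cubic equation on $\T^2$ with white noise dispersion, for data of any mass.

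Next let $B^{H_k}$, $k\ge1$, be independent with $\frac13>H_k\searrow0$, and let $c_k>0$ satisfy $\sum_kc_kH_k^{-1/2}<\infty$. By \cite[Theorem 1]{BMNZ} and scaling, $\E\sup_{t\le T}|B_t^{H}|\le C_TH^{-1/2}$. Hence, as in \cite[Lemma 3.1]{BBMP}, the series
\[
\Bb_t:=\sum_{k\ge1}c_kB_t^{H_k}
\]
converges locally uniformly almost surely, and $\Bb$ has continuous paths.

\begin{corollary}\label{cor:sum}
Let $w=\varphi+\varepsilon\Bb$. There is an event of probability one on which \eqref{eq:main} is globally well-posed for all $d\le4$, all $M$, all $\lambda\in\R$ and all $\sigma\in[\frac2d,\frac4d)$.
\end{corollary}

\begin{proof}
By the Arzel\`a--Ascoli theorem, the paths satisfying Definition \ref{def:regular} with a given constant $K_w$ form a closed subset of $C([0,T])$. So the $(h,1)$-regular paths form a Borel set.

Given $h\in(0,\frac13)$, choose $k$ with $H_k<h$. The continuous process $w-\varepsilon c_kB^{H_k}$ is independent of $B^{H_k}$. Conditioning on it and applying Theorem \ref{thm:localtime}, we see that $w$ is almost surely $(h,1)$-regular on $[0,T]$. For $\alpha=1$ condition \eqref{eq:condition} reads $2\le d\sigma<\frac4{1+h}$. It remains to let $h\to0$ and $T\to\infty$ along sequences.
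\end{proof}

\begin{remark}
Since $\varphi$ is arbitrary, the modulations that prevent blow-up on $[0,T]$ for all $\sigma\in[\frac2d,\frac4d)$ are prevalent among continuous paths starting at zero, in the sense used in \cite{GG}. We make no claim for $\sigma\ge\frac4d$, and we do not claim that $\Theta(H)$ is optimal for a fixed $H$.
\end{remark}

\appendix

\section{Regularity of the local time}

Results of the following kind are classical; see \cite{Ber,Pitt} and compare \cite[Appendix B]{BBMP}. We give a proof because we need the precise exponents and an arbitrary deterministic shift.

\begin{theorem}\label{thm:localtime}
Let $0<H\le\frac12$, $h>H$ and $0<\alpha\le1$ with $H(1+2\alpha)<1$. Let $\varphi$ be continuous and $\varepsilon\ne0$. Then $w=\varphi+\varepsilon B^H$ almost surely satisfies \eqref{eq:occ} and \eqref{eq:L} on $[0,T]$ with a finite random constant $K_w$.
\end{theorem}

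\begin{proof}
Let $n\ge2$ be even and let $\beta>0$ satisfy $H(1+2\beta)<1$. Let $L_{s,t}^\epsilon$ be the convolution of the occupation measure of $w$ on $[s,t]$ with the heat kernel at time $\epsilon$. We equip the Bessel potential space $W^{\beta,n}(\R)$ with the norm $\|(1-\partial_a^2)^{\beta/2}\cdot\|_{L^n(\R)}$, and claim that uniformly in $\epsilon$
\begin{equation}\label{eq:moment}
\E\|L_{s,t}^\epsilon\|_{W^{\beta,n}}^n\lesssim(t-s)^{n(1-H(1+\beta))}.
\end{equation}
Write $\langle\xi\rangle:=(1+\xi^2)^{1/2}$. By Fourier inversion and symmetry, the left-hand side is at most a constant times
\[
\int_{s<\tau_1<\dots<\tau_n<t}\int_{\xi_1+\dots+\xi_n=0}\prod_{j=1}^n\langle\xi_j\rangle^\beta\,\exp\Big(-\frac{\varepsilon^2}2\Var\sum_{j=1}^n\xi_jB_{\tau_j}^H\Big)\,d\xi\,d\tau .
\]
Substitute $\zeta_j:=\xi_j+\dots+\xi_n$ and $\theta_j:=\tau_j-\tau_{j-1}$ for $2\le j\le n$, and put $\zeta_1=\zeta_{n+1}=0$. Then
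\[
\sum_{j=1}^n\xi_jB^H_{\tau_j}=\sum_{j=2}^n\zeta_j\big(B^H_{\tau_j}-B^H_{\tau_{j-1}}\big).
\]
The determinant of a Gaussian covariance matrix is the product of the successive conditional variances. So by Lemma \ref{lem:LND} the correlation matrix of these increments has determinant at least $\mathfrak K_H^{n-1}$. Its eigenvalues are at most $n$, and hence they are bounded below by a constant $c_n>0$. The variance above is therefore at least $c_n\sum_{j\ge2}\zeta_j^2\theta_j^{2H}$.

Since $\xi_j=\zeta_j-\zeta_{j+1}$, the product $\prod_j\langle\xi_j\rangle^\beta$ is bounded by a constant times a finite sum of terms $\prod_{j\ge2}\langle\zeta_j\rangle^{\beta e_j}$ with $e_j\in\{0,1,2\}$ and $\sum_je_j\le n$. For each such term the integral in $\zeta$ is at most a constant times $\prod_{j\ge2}\theta_j^{-H(1+\beta e_j)}$. All the exponents exceed $-1$. Integration in $\tau$ gives a constant times $(t-s)^{n-H(n-1)-H\beta\sum_je_j}$, which proves \eqref{eq:moment}.

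The norm in \eqref{eq:moment} increases as $\epsilon\searrow0$. By monotone convergence and reflexivity, the occupation measure almost surely has a density $L_{s,t}\in W^{\beta,n}$ obeying the same moment bound. By Kolmogorov's criterion, $t\mapsto L_{0,t}\in W^{\beta,n}$ has a modification that is H\"older continuous of every positive order below $1-H(1+\beta)-\frac1n$. By continuity, \eqref{eq:occ} then holds for all $s<t$ with $L_{s,t}=L_{0,t}-L_{0,s}$.

First take $\beta$ so small that $H(1+\beta)<h$, and take $n$ large. The embedding $W^{\beta,n}\subset L^\infty$ gives the first bound in \eqref{eq:L}. Then take $\beta>\alpha$ with $H(1+2\beta)<1$ and $H(1+\beta)<h(1+\alpha)$, and again take $n$ large. The Sobolev inequality $[\phi]_\alpha\lesssim\|\phi\|_{W^{\beta,n}}$, valid for $\beta-\frac1n>\alpha$, gives the second bound.
\end{proof}

\section{Integration by parts formula}

This appendix makes \eqref{eq:idea} rigorous. For $\alpha<1$ only a part of the derivative can be moved onto the local time. Recall that $P_f(a)=P(S(a)f)$.

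\begin{theorem}\label{thm:ibp}
Let $w$ be $(h,\alpha)$-regular, $N\ge1$ and $|f|_N,|\wt f|_N\le B$. Then $P_f\in W^{1,1}(J)$, and for all $0\le s<t\le T$
\begin{align}
2\big(\nabla f,\nabla X_{s,t}(f)\big)&=\lambda\int_\R L_{s,t}(a)P_f'(a)\,da,\label{eq:identity}\\
\Big|\int_\R L_{s,t}(a)\big(P_f-P_{\wt f}\big)'(a)\,da\Big|&\lesssim(t-s)^\gamma N^{\nu+2-2\alpha}|f-\wt f|_N .\label{eq:ibp}
\end{align}
\end{theorem}

\begin{proof}
Put $G_f(a):=2\big(\nabla S(a)f,\,i\nabla g(S(a)f)\big)$ and $\eta:=|f-\wt f|_N$, which we may assume to be positive. Let $\afr(a)$ and $\zfr(a)$ be the quantities of Lemma \ref{lem:nonlinear} for $(S(a)f,S(a)\wt f,\eta)$. By \eqref{eq:Z} and \eqref{eq:W}, $\|\afr\|_{L^m(J)}\lesssim N^\nu$ and $\|\zfr\|_{L^r(J)}\lesssim1$. So \eqref{eq:non2} and H\"older's inequality give
\begin{equation}\label{eq:PG}
\|P_f-P_{\wt f}\|_{L^1(J)}+N^{-2}\|G_f-G_{\wt f}\|_{L^1(J)}\lesssim N^\nu|f-\wt f|_N .
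\end{equation}
The case $\wt f=0$ shows in particular that the integral defining $G_f(a)$ converges absolutely for almost every $a$.

If $f$ belongs to all Sobolev spaces $H^k$ and $z=S(a)f$, then
\[
P_f'(a)=2\big(g(z),i\Delta z\big)=2\big(\nabla z,i\nabla g(z)\big)=G_f(a).
\]
By density and \eqref{eq:PG}, we have $P_f\in W^{1,1}(J)$ and $P_f'=G_f$ for every $f\in H^1$.

For a test function $\psi$ with values in $\mathbb C^d$,
\[
\big(\psi,\nabla X_{s,t}(f)\big)=\lambda\int_s^t\big(S(w_\tau)\psi,\,i\nabla g(S(w_\tau)f)\big)\,d\tau .
\]
The bounds in \eqref{eq:dual} show that both sides are continuous in $\psi\in L^2$. Taking $\psi=\nabla f$ and using \eqref{eq:occ}, we obtain \eqref{eq:identity}.

Finally, put $F:=P_f-P_{\wt f}$ and $\epsilon:=N^{-2}\le1$. Let $\phi$ be the convolution of $L_{s,t}$ with a mollifier supported in $(-\epsilon,\epsilon)$. As $L_{s,t}$ vanishes outside the range of $w$, the function $\phi$ is supported in the interior of $J$. Moreover,
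\[
\|L_{s,t}-\phi\|_\infty\le\epsilon^\alpha[L_{s,t}]_\alpha,\qquad\|\phi'\|_\infty\lesssim\epsilon^{\alpha-1}[L_{s,t}]_\alpha .
\]
Integrating by parts, we find
\begin{align*}
\Big|\int L_{s,t}F'\,da\Big|&=\Big|\int(L_{s,t}-\phi)F'\,da-\int\phi'F\,da\Big|\\
&\lesssim[L_{s,t}]_\alpha\Big(N^{-2\alpha}\|F'\|_{L^1(J)}+N^{2-2\alpha}\|F\|_{L^1(J)}\Big).
\end{align*}
Now \eqref{eq:ibp} follows from \eqref{eq:PG} and \eqref{eq:L}.
\end{proof}

\section{Technical results}

The first lemma is a form of the embedding $V^2\subset U^q$, $q>2$, from \cite{KT,HHK}.

\begin{lemma}\label{lem:transfer}
Let $2<q<\infty$, and let $\|\cdot\|_\Xcal$ be a lower semicontinuous seminorm on $H^1$ with values in $[0,\infty]$. Suppose that $\|S(w_\tau)f\|_{L^q(I;\Xcal)}\le K|f|_N$ for all $f\in H^1$. Then for all $v\in V_N(I)$
\[
\|S(w_\tau)v_\tau\|_{L^q(I;\Xcal)}\le C_qK\|v\|_{V_N(I)},
\]
where $C_q$ depends only on $q$.
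\end{lemma}

\begin{proof}
Let $\|v\|_{V_N(I)}=1$ and $n\ge0$. Starting from the left endpoint $t_0$ of $I$, let $t_{k+1}$ be the first time after $t_k$ at which $|v_t-v_{t_k}|_N=2^{-n}$. At most $4^n$ such times exist. Let $v^n$ be the step function which equals $v_{t_k}$ from $t_k$ until the next of these times, or until the end of $I$. Then $|v_t-v_t^n|_N\le2^{-n}$ on $I$.

The step function $v^{n+1}-v^n$ has at most $7\cdot4^n$ steps, and its values have norm at most $2^{1-n}$. Applying the hypothesis on each step gives
\[
\|S(w_\tau)(v_\tau^{n+1}-v_\tau^n)\|_{L^q(I;\Xcal)}\le K\,(7\cdot4^n)^{1/q}\,2^{1-n}.
\]
This is summable because $q>2$. Likewise, $v^0$ has at most two steps and contributes at most $2K$. Lower semicontinuity and Fatou's lemma finish the proof.
\end{proof}

\begin{lemma}\label{lem:nonlinear}
Let $f,\wt f\in H^1$, $\eta>0$ and $y:=(f-\wt f)/\eta$. Put
\[
\afr:=\|f\|_W^{2\sigma}+\|\wt f\|_W^{2\sigma}+\|y\|_W^{2\sigma},\qquad
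\zfr:=\|D_Nf\|_Z+\|D_N\wt f\|_Z+\|D_Ny\|_Z .
\]
Then for every $\psi\in L^2$
\begin{gather}
\int_M\big|D_N(g(f)-g(\wt f))\big|\,|\psi|\,dx\lesssim\eta\,\afr\,\zfr\,\|\psi\|_Z,\label{eq:non1}\\
|P(f)-P(\wt f)|+N^{-2}\int_M\big|\nabla f\cdot\overline{\nabla g(f)}-\nabla\wt f\cdot\overline{\nabla g(\wt f)}\big|\,dx\lesssim\eta\,\afr\,\zfr^2 .\label{eq:non2}
\end{gather}
\end{lemma}

\begin{proof}
The real Jacobian $g'$ is smooth away from the origin and homogeneous of degree $2\sigma\ge1$. Hence
\[
|g'(z)|\lesssim|z|^{2\sigma},\qquad|g'(z)-g'(\wt z)|\lesssim(|z|+|\wt z|)^{2\sigma-1}|z-\wt z| .
\]
Let $A:=|f|^{2\sigma}+|\wt f|^{2\sigma}+|y|^{2\sigma}$ and $Y:=|D_Nf|+|D_N\wt f|+|D_Ny|$. Since $(|f|+|\wt f|)^{2\sigma-1}|y|\lesssim A$, the chain rule gives almost everywhere
\[
|D_Ng(f)|\lesssim AY,\qquad\big|D_N(g(f)-g(\wt f))\big|\lesssim\eta AY .
\]
The second bound and \eqref{eq:tri} imply \eqref{eq:non1}. Because $|f|^{2\sigma+2}=f\,\overline{g(f)}$, the left-hand side of \eqref{eq:non2} is at most a constant times
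\[
\int_M\Big(|D_N(f-\wt f)|\,|D_Ng(f)|+|D_N\wt f|\,\big|D_N(g(f)-g(\wt f))\big|\Big)dx\lesssim\eta\int_MAY^2dx .
\]
Another application of \eqref{eq:tri} yields \eqref{eq:non2}.
\end{proof}

\end{document}
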